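\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
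\newcommand{\cW}{\mathcal W}
\newcommand{\Gale}{\mathscr G}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Can}{Can}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Gale duality for holonomic D-modules]{The Fourier transform of holonomic D-modules:\\ Stokes data, Gale duality and factorisations of $1-T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Douçot and Hohl proved that the Fourier transform acts by Gale duality on the Stokes filtrations of connections on the affine line with a symmetric irregular class. We extend their theorem to all holonomic D-modules on the affine line, with any number of irregular singularities and arbitrary slopes, levels and multiplicities.

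(1) After a choice of origins, the Stokes data of a holonomic module are equivalent to a factorisation $D\wh D=1-T$ by matrices of Laurent polynomials, with prescribed behaviour at $T=0$ and $T=\infty$, together with finitely many flags.

(2) The Fourier transform exchanges the two factors and keeps the flags. For symmetric irregular classes, setting $T=1$ gives back the Gale transform of point configurations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context: Fourier transform of Stokes data}

Let $M$ be a holonomic module over $\cD=\C[z]\langle\partial_z\rangle$. Its Fourier transform $\wh M$ is the same vector space, with a dual variable acting by $w=-\partial_z$ and $\partial_w=z$. On solutions, this corresponds to integrals $\int y(z)e^{zw}dz$. The module $M$ is determined by its monodromy, its vanishing cycles and its Stokes filtrations, which together we call its Stokes data. The problem is to express the Stokes data of $\wh M$ through those of $M$.

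Two kinds of answers are known. Malgrange \cite{Mal91} and T.~Mochizuki \cite{Moc} treat all holonomic modules, by procedures with several stages. Mochizuki, for instance, separates the singular points and the slopes, transforms each piece by its own rule, and reassembles the result by successive extensions. More direct rules are known for special classes, such as regular modules \cite{DHMS}, systems of pure Gaussian type \cite{Sab16}, elementary connections \cite{HS} and certain connections with one level \cite{DH24}.

A particularly simple rule was found by Douçot and Hohl \cite[Theorem 1.1]{DH26}. They consider connections on $\mathbb A^1$ whose exponential factors at infinity are the functions $\zeta z^{b/a}$ with $\zeta^a=1$, each of multiplicity one, where $b>a$. The recessive solutions and the subdominant solutions then form two configurations of $b$ points in $\mathbb P^{a-1}$, and each determines the Stokes filtration. Their theorem says that the Fourier transform exchanges the two kinds of configurations through Gale duality. They ask about more general situations, in particular those with several irregular singularities.

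\subsection{Our setup: Arbitrary holonomic modules}

We prove such a theorem for every holonomic module. The only preparation is a choice of origins. Call $M$ \emph{admissible} if $0$ is a nonsingular point of both $M$ and $\wh M$, and neither module has two singular points on the same ray from $0$. Any finite collection of holonomic modules becomes admissible after generic translations of $z$ and $w$, and these translations only relabel the Stokes data.

The \emph{type} of $M$ records its singular points and exponential factors (see \S\ref{sec:gale}). We give a factor of slope $k$ at infinity the \emph{width} $\lambda=1/k$, and a singular point at finite distance the width $0$. For an admissible module all widths lie in $[0,1]$.

\subsection{Stokes data from Gale data}

When several slopes occur, a configuration of subspaces of the solution space is no longer enough. We work instead over $R=\C[T^{\pm1}]$, where $T$ is the deck transformation of the Riemann surface of $\log z$. On that surface, consider chains with coefficients in the solutions of $M$ which decay at infinity. Those allowed to end at $0$ form a free $R$-module $\cH^-$. Those with no boundary at $0$ form a submodule $\cH^+$. We write
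\[
D\colon\cH^+\longrightarrow\cH^-
\]
for the inclusion. Its cokernel is the space $V$ of solutions at $0$, which is killed by $1-T$. There is the following additional structure.
\begin{itemize}
\item Both modules are filtered by the width, and the two filtrations are opposite over $\C(T)$.
\item The graded pieces of width $\lambda$ are direct sums of finite-dimensional spaces $W^\pm_{\lambda,\beta}$, indexed by angles $\beta$. For $\lambda>0$, the $W^-_{\lambda,\beta}$ are spaces of recessive solutions and the $W^+_{\lambda,\beta}$ are dominant quotients. For $\lambda=0$, both are spaces of vanishing cycles.
\item The rational map induced by $D$ between the pieces of width $\lambda$ has invertible leading terms $W^+_{\lambda,\beta}\to W^-_{\lambda,\beta\mp\lambda\pi}$ at $T=0$ and $T=\infty$.
\item Each $W^\pm_{\lambda,\beta}$ carries a flag, and the leading terms put these flags in prescribed relative positions.
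\end{itemize}
We call such an object a \emph{Gale datum} (Definition \ref{def:gale}), and denote that of $M$ by $G(M)$.

\begin{theorem}[Corollary \ref{cor:stokes-gale} and Theorem \ref{thm:classification}]\label{thm:A}
For every type $\Theta$, the functor $G$ is an anti-equivalence from the admissible holonomic modules of type $\Theta$ to the Gale data of type $\Theta$. The Stokes data of $M$ and the Gale datum $G(M)$ are obtained from each other by the explicit constructions of Propositions \ref{prop:oneslope} and \ref{prop:quiver} and Lemma \ref{lem:chain}.
\end{theorem}

\subsection{Fourier transform from the Gale transform}

The \emph{Gale transform} $\Gale$ replaces $D$ by the complementary factor of $1-T$:
\begin{equation}\label{eq:gale}
\begin{gathered}
\wh\cH^+=\cH^-,\qquad \wh\cH^-=\cH^+,\qquad \wh D=(1-T)D^{-1},\qquad \wh T=T^{-1},\\
\wh W^+_{1-\lambda,-\beta}=W^-_{\lambda,\beta},\qquad \wh W^-_{1-\lambda,\pi-\beta}=W^+_{\lambda,\beta}.
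\end{gathered}
\end{equation}
The filtrations and flags are kept, and only their labels change. Our main result is the following.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:B}
For every admissible holonomic module $M$ there is a natural isomorphism
\[
G(\wh M)\simeq\Gale(G(M)).
\]
\end{theorem}

Thus one formula treats all singular points and all slopes at once. At $T=1$ it gives an exact sequence
\[
0\longrightarrow V\longrightarrow\cH^+/(1-T)\cH^+\longrightarrow\wh V\longrightarrow0,
\]
where $\wh V$ is the space of solutions of $\wh M$ at $0$. For a symmetric irregular class the middle term is a sum of $b$ lines, and we recover the theorem of Douçot and Hohl (Corollary \ref{cor:config}).

The proof is based on the Mellin transform. It turns $T$ into $e^{2\pi is}$, and the identity $D\wh D=1-T$ comes from $\Gamma(s)\Gamma(1-s)=\pi/\sin\pi s$.

\subsection{Stokes filtrations at finite distance}

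In Theorem \ref{thm:A}, an irregular singularity $c\in\C$ is recorded by a Stokes filtration on the vanishing cycles $\Phi$ at $c$. The more usual invariant is the Stokes filtration on the solutions $\Psi$ near $c$. The two are related by a local form of \eqref{eq:gale}. We attach pairs of $R$-modules $\cP^+\subset\cP^-$ to $\Psi$ and $\cQ^+\subset\cQ^-$ to $\Phi$, which determine the two filtrations.

\begin{theorem}[Theorem \ref{thm:local}]\label{thm:C}
The canonical map and the variation map between $\Psi$ and $\Phi$ lift to maps $\cP^-\rightleftarrows\cQ^-$ whose two composites are $1-T$. These lifts give identifications
\[
\cP^+=\cQ^+,\qquad \cP^-=\cQ^-\times_\Phi\Psi,\qquad \cQ^-=\cP^-\times_{\gr_0\Psi}\gr_0\Phi,
\]
compatible with the filtrations, gradings and flags.
\end{theorem}

Together, the three theorems compute the Stokes filtrations of $\wh M$ at all its singular points.

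\subsection{Relation to earlier work, and outlook}

That the Stokes data of $\wh M$ can be determined from those of $M$ is due to Malgrange and Mochizuki. What is new here is a description of all Stokes data that is symmetric in $M$ and $\wh M$, and the resulting formula \eqref{eq:gale}. Our proofs do not use the transformation rules of \cite{Mal91,Moc,DH26}, but several ideas come from elsewhere.

The exchange of decaying and growing solutions by the Legendre transform, and the use of microsolutions at finite distance, are Malgrange's \cite{Mal91}. The decomposition by intervals and the reduction slope by slope in \S\ref{sec:pairs} underlie Mochizuki's Stokes shells \cite{Moc}. The description of vanishing cycles in \S\ref{subsec:quiver} is a form of the one by Kapranov and Schechtman \cite{KS}. Krichever \cite{Kri} observed that a scalar difference operator of period $n$ is superperiodic exactly when it divides the $n$-step shift plus or minus $1$. In the coprime case he identified the complementary factor, up to an involution, with the combinatorial Gale transform of \cite{MOST}. Formula \eqref{eq:gale} is modelled on this. Our chains are those of rapid decay homology \cite{BE}, and $D$ is an analogue of Birkhoff's connection matrix for the Mellin transform of $M$. See \cite{Fab} for Mellin transforms of rapidly decaying solutions, and \cite{Sha} for Stokes structures of difference modules.

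We work with Stokes filtrations throughout. Stokes matrices follow from them by the procedure of \cite{Boa}, but we do not give closed formulas for their entries. It would be interesting to find such formulas, and with them an analogue of the frieze patterns of \cite{DH26} for several slopes.

\subsection*{Structure of the article}
Section \ref{sec:stokes} fixes notation and contains three preliminary lemmas. Section \ref{sec:pairs} translates Stokes filtrations and vanishing cycles into linear algebra over $R$, and Section \ref{sec:gale} defines the Gale transform. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:fourier}, and Theorem \ref{thm:C} in Section \ref{sec:local}. Section \ref{sec:examples} contains two examples.

\section{Stokes filtered local systems}\label{sec:stokes}

This section collects what we need about Stokes filtrations and the Legendre transform. General references are \cite{Mal91,Sab13}.

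\subsection{Exponential factors and Stokes filtrations}

We regard a sheaf on the circle of directions as a $2\pi\Z$-equivariant sheaf on $\R$. Its sections and cohomology groups are modules over $R=\C[T^{\pm1}]$, where $T$ moves supports by $+2\pi$. A local system is identified with the finite-dimensional $R$-module of its sections over $\R$. We put $K=\C(T)$, and a subscript $K$ denotes extension of scalars. If $W$ is a vector space and $J$ an interval, $W_J$ is the constant sheaf on $J$ extended by zero.

An \emph{exponential factor} is a finite sum $q=\sum a_jz^{k_j}$ with $k_j\in\Q_{>0}$, seen as a function on the Riemann surface of $\log z$. If $q\neq0$, its \emph{slope} is the largest exponent and its \emph{width} is the inverse of the slope. We write $q<_\theta q'$ if the leading term of $q-q'$ has negative real part for $\arg z=\theta$. If two distinct factors are not comparable at $\theta$, then $\theta$ is a \emph{Stokes direction} for them. An \emph{index set} is a finite set of factors which is stable under monodromy.

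\begin{definition}
A \emph{Stokes filtration} indexed by $I$ on a local system $L$ is an equivariant family of subsheaves $L_{\le q}$ which admits, near every direction, a \emph{splitting} $L=\bigoplus_{q\in I}L_q$ with
\[
L_{\le q,\theta}=\bigoplus_{q'\le_\theta q}L_{q'}.
\]
\end{definition}

The \emph{multiplicity} $\dim L_q$ may be zero. The same formula defines $L_{\le q}$, and similarly $L_{<q}$, for any factor $q$. We put $\gr_0L=L_{\le0}/L_{<0}$. Since $L_{\le q,\theta}=L_{\le q,\theta-0}\cap L_{\le q,\theta+0}$, it is enough to describe a Stokes filtration in generic directions. The next lemma is classical \cite{Mal83}.

\begin{lemma}\label{lem:split}
If any two factors have at most one Stokes direction in a bounded open interval $J$, there is a splitting on all of $J$.
\end{lemma}

\begin{proof}
Suppose a splitting is valid from the left end of $J$ up to a Stokes direction $\theta$. With the orders at the left end, at $\theta-0$ and at $\theta+0$, it defines three flags. Let $U_0,U_1,U_2$ be the unipotent radicals of their stabilisers. Some $u\in U_1$ carries our splitting to one valid near $\theta$. Write $u=u_0u_2$ with $u_0\in U_1\cap U_0$ and $u_2\in U_1\cap U_0^{\mathrm{op}}$. No pair of factors changes order twice. Hence $u_0$ preserves all the flags to the left of $\theta$, and $u_2\in U_2$. Applying $u_0$ therefore gives a splitting valid up to and beyond $\theta$.
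\end{proof}

\subsection{Distinguished intervals and bands}\label{subsec:bands}

Put $J_{\lambda,\beta}=(\beta-\lambda\pi/2,\beta+\lambda\pi/2)$. For a factor $q$ of width $\lambda$, the Stokes directions of $q$ and $0$ cut $\R$ into intervals of this form. They are alternately \emph{decreasing} ($q<_\theta0$) and \emph{increasing} ($0<_\theta q$).

To treat $z$ and $w$ alike, we lift these intervals to the torus of pairs $(\arg z,\arg w)$. For $\lambda\in\Q_{\ge0}$ define arcs
\[
A^\pm_{\lambda,\beta}:\qquad \arg z=\beta+\lambda t,\qquad \arg(\mp zw)=t,\qquad |t|\le\pi/2.
\]
The arc $A^+_{\lambda,\beta}$ meets $A^-_{\lambda,\beta-\lambda\pi}$ at its end $t=-\pi/2$, and $A^-_{\lambda,\beta+\lambda\pi}$ at its end $t=\pi/2$. So for fixed $\lambda$ the arcs join up to form circles, which we call \emph{bands} of width $\lambda$.

A factor $q(z)$ of width $\lambda$ runs along a band if we give $w$ the argument of the leading term of $-q'(z)$. Over a decreasing interval $J_{\lambda,\beta}$ it follows $A^-_{\lambda,\beta}$, and over an increasing one it follows $A^+_{\lambda,\beta}$. Factors on the same arc have positively proportional leading terms. We shall also attach to a point $c\in\C^*$ factors in the variable $w$, of the form $cw+o(w)$. We let them run along the band $\arg z=\arg c$ of width $0$.

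In both cases, the members of an index set that run along a band $B$ form a finite covering of $B$ with ordered fibres. So we can speak of Stokes filtrations on local systems on $B$.

\subsection{The Legendre transform}

Let $q(z)$ have width $\lambda<1$. Solve $w=-q'(z)$ for $z$, and keep the positive powers of $w$ in the critical value $q(z)+zw$. This gives the \emph{Legendre transform} $\wh q(w)$, of width $1-\lambda$. The same rule applies to a factor $q(u)$ at $u=0$, that is, to a Puiseux polynomial in $1/u$. If it has width $\lambda$, then $\wh q$ has width $1+\lambda$. In both cases the construction is invertible, and it matches the pairs (factor, direction) on the two sides.

\begin{lemma}\label{lem:order}
If $q_0$ and $q_1$ have positively proportional leading terms, they define the same correspondence $\theta\mapsto\wh\theta$ of directions, and $q_0<_\theta q_1$ if and only if $\wh q_0<_{\wh\theta}\wh q_1$.
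\end{lemma}

\begin{proof}
Put $q_x=(1-x)q_0+xq_1$ for $x\in[0,1]$, and let $z_x(w)$ be the critical point. As $w\to\infty$ in the direction $\wh\theta$, we have $\arg z_x(w)\to\theta$ uniformly in $x$. The derivative of the critical value with respect to $x$ is $(q_1-q_0)(z_x(w))$. Integrating over $x$ shows that the leading terms of $\wh q_1-\wh q_0$ at $\wh\theta$ and of $q_1-q_0$ at $\theta$ have the same argument.
\end{proof}

We write $f\preceq e^q$ at $\theta$ if $fe^{-q}$ has moderate growth in a sector around $\theta$.

\begin{lemma}\label{lem:saddle}
Let $f(x)$ be holomorphic with $f\preceq e^q$ at $\theta$. Let $F(y)=\int f(x)e^{\pm xy}dx$, integrated from a fixed point to the singular point in the direction $\theta$. Assume that we are in one of the following cases:
\begin{enumerate}
\item[(a)] $x\to\infty$, the slope of $q$ is $>1$, $q<_\theta0$, and $y\to\infty$;
\item[(b)] $x\to0$, $q<_\theta0$, and $y\to\infty$;
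\item[(c)] $x\to\infty$, the slope of $q$ is $<1$, $0<_\theta q$, and $y\to0$.
\end{enumerate}
Then $F\preceq e^{\wh q}$ in the direction corresponding to $\theta$, where $\wh q$ is the critical value of $q(x)\pm xy$.
\end{lemma}

\begin{proof}
Turn the ray of integration so that it passes through the critical point $x(y)$. The part of the path which stays away from the singular point contributes $O(e^{C|y|})$, $O(e^{-\epsilon|y|})$ and $O(1)$ in the three cases, which is negligible. On the rest of the ray, $\Re(q(x)\pm xy)$ is a concave function of $|x|$, because its second derivative is governed by the leading term of $q$. So it is at most its value $\Re\wh q(y)$ at $x(y)$. Between a suitable fixed multiple of $x(y)$ and the singular point, it is even at most $\Re\wh q(y)-\delta|q(x)|$ for some $\delta>0$. Hence the integral is bounded by a power of $|y|$ times $e^{\Re\wh q(y)}$.
\end{proof}

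\section{Stokes filtrations from recessive and dominant solutions}\label{sec:pairs}

In this section we show that any Stokes filtered local system is equivalent to a pair of filtered $R$-modules. We treat one slope first. Vanishing cycles then appear as the case of width zero.

\subsection{Elementary triples}

A \emph{graded module} is a finitely generated $R$-module $\cW=\bigoplus_{\beta\in\R}W_\beta$ with $TW_\beta=W_{\beta+2\pi}$. It is free. An element of $\cW_K$ has Laurent expansions at $T=0$ and at $T=\infty$. They are elements of $\prod_\beta W_\beta$, with support bounded below and above respectively.

Let $\cN$ be an $R$-module with two submodules $\cW^\pm$ of finite codimension over $\C$, each equipped with a grading. Then $\cW^+_K=\cN_K=\cW^-_K$. Let $\Delta\colon\cW^+_K\to\cW^-_K$ be this identification. Its two expansions are series of homogeneous maps.

\begin{definition}
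The triple $(\cN,\cW^+,\cW^-)$ is \emph{elementary of width $\lambda$} if the expansion of $\Delta$ at $T=0$ has a bijective lowest term $d_0$ of degree $-\lambda\pi$, and the expansion at $T=\infty$ has a bijective highest term $d_\infty$ of degree $\lambda\pi$.
\end{definition}

Put $h=\lambda\pi/2$, and let $e_0^\pm(n)$ and $e_\infty^\pm(n)$ be the expansions of $n\in\cN$ in terms of $\cW^\pm$. The definition is equivalent to requiring, for all $n$, the equalities in
\begin{equation}\label{eq:val}
\begin{aligned}
\nu_0(n)&:=\inf\supp e_0^+(n)-h=\inf\supp e_0^-(n)+h,\\
\nu_\infty(n)&:=\sup\supp e_\infty^+(n)+h=\sup\supp e_\infty^-(n)-h.
\end{aligned}
\end{equation}
We shall use the following remark to recognise expansions. Since $\cN/\cW^\pm$ is a torsion module, $e_0^\pm$ is the only $R$-linear extension of the inclusion of $\cW^\pm$ into the series with support bounded below. The same holds for $e_\infty^\pm$.

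Place the space $W^\pm_\beta$ on the arc $A^\pm_{\lambda,\beta}$, identifying $\beta$ and $\beta+2\pi$ by $T$, and glue adjacent arcs by $d_0$ and $d_\infty$. This gives a local system $W_B$ on each band $B$ of width $\lambda$. A \emph{decoration} by an index set $I$ is a Stokes filtration on each $W_B$, indexed by the members of $I$ that run along $B$. If there are none, $W_B$ must be zero. Multiplying the gluing maps by nonzero scalars does not change this notion.

\begin{remark}\label{rem:flags}
A decoration is a finite collection of flags. Indeed, fix the same generic parameter $t$ on every arc. Between the chosen points of two adjacent arcs, two factors have at most one Stokes direction. By Lemma \ref{lem:split}, a decoration is the same as a flag in each $W_\beta^\pm$ (for $\beta$ modulo $2\pi$), indexed by the factors, such that adjacent flags have a common splitting indexed by the factors. The flags in between do not depend on that splitting, since a map preserving the two end flags preserves them too. If only one factor passes through each arc, the decoration carries no information.
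\end{remark}

We shall also use a concrete model for cohomology. Let $N$ be a constructible subsheaf of a local system $L$, and write $\ol y$ for the section of $L/N$ defined by $y\in L$. The resolution $L\to L/N$ of $N$ gives
\begin{equation}\label{eq:model}
H^1_c(\R,N)=\{(y,\sigma)\in L\times\Gamma(\R,L/N):\ \sigma=0\text{ near }-\infty,\ \sigma=\ol y\text{ near }+\infty\}.
\end{equation}
A vector $v\in N_\theta$ has a class $[v,\theta]=(v,1_{\ge\theta}\ol v)$ supported at the point $\theta$. It is locally constant in $\theta$.

\subsection{One slope}

Let $\lambda>0$ and write $J_\beta=J_{\lambda,\beta}$. For an elementary triple put $L=\cN/\cW^+$ and $L'=\cN/\cW^-$. The map $e_0^+-e_\infty^+$ kills $\cW^+$, so its components are maps
\[
\alpha_\beta\colon L\longrightarrow W^+_\beta.
\]
By \eqref{eq:val}, for $x\in W^-_\beta$ we have
\begin{equation}\label{eq:alpha}
\alpha_{\beta+2h}(x)=d_0^{-1}x,\qquad \alpha_{\beta-2h}(x)=-d_\infty^{-1}x,\qquad \alpha_\gamma(x)=0\quad\text{if }|\gamma-\beta|<2h.
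\end{equation}
In particular $W^-_\beta$ embeds in $L$. We call the $W^-_\beta$ the \emph{recessive subspaces} of $L$ and the $W^+_\beta$ its \emph{dominant quotients}.

\begin{proposition}\label{prop:oneslope}
Let $I$ be an index set of factors of width $\lambda$. The rule
\[
\cN=H^1_c(\R,L_{\le0}),\qquad \cW^-=H^1_c(\R,L_{<0}),\qquad \cW^+=\Gamma_c(\R,L/L_{\le0})
\]
gives an equivalence from Stokes filtered local systems indexed by $I\cup\{0\}$ to elementary triples of width $\lambda$ decorated by $I$. We have $L'=\gr_0L$. For generic $\theta$ the filtration is recovered by
\begin{equation}\label{eq:recover}
L_{\le q,\theta}=\begin{cases}
\bigoplus_{J_\beta\ni\theta}W^-_{\beta,\le q}&\text{if }q<_\theta0,\\[2pt]
\{y\in L:\alpha_\beta(y)\in W^+_{\beta,\le q}\text{ whenever }\theta\in J_\beta\}&\text{if }0\le_\theta q.
\end{cases}
\end{equation}
Here $W^\pm_{\beta,\le q}$ is the step of the decoration at $\theta$ made up of the factors $\le_\theta q$.
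\end{proposition}

\begin{proof}
Call a \emph{coarse filtration} of a local system $L$ a pair of subsheaves $L_{<0}\subset L_{\le0}$ such that $L_{\le0}/L_{<0}$ is a local system and
\begin{equation}\label{eq:coarse}
L_{<0}=\bigoplus_\beta(W^-_\beta)_{J_\beta},\qquad L/L_{\le0}=\bigoplus_\beta(W^+_\beta)_{\ol J_\beta}.
\end{equation}
All the intervals have the same length, so there are no nonzero maps between different summands of either sum. The decompositions are therefore unique and functorial.

\emph{Step 1: coarse filtrations are equivalent to elementary triples.} Start with a coarse filtration. The long exact sequences show that $\cW^\pm=\bigoplus W^\pm_\beta$ are submodules of $\cN$, with quotients $L$ and $L_{\le0}/L_{<0}$. A constant sheaf has no compactly supported cohomology on a closed half-line, so
\[
\bigoplus_{\beta+h\le\theta}W^-_\beta\simeq H^1_c\big((-\infty,\theta],L_{\le0}\big)\simeq\bigoplus_{\beta-h\le\theta}W^+_\beta.
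\]
As $\theta\to+\infty$, restriction to these half-lines defines $R$-linear extensions of the inclusions of $\cW^\pm$, which must be $e_0^\pm$. Thus both expressions for $\nu_0(n)$ exceed $\theta$ exactly when the restriction of $n$ vanishes. The same argument applies to $\nu_\infty$, so the triple is elementary. In the model \eqref{eq:model} we have $e_0^+(y,\sigma)=\sigma$ and $e_\infty^+(y,\sigma)=\sigma-\ol y$. Hence $\alpha_\beta$ is the projection given by \eqref{eq:coarse}.

Conversely, start with an elementary triple and put
\begin{equation}\label{eq:Ntheta}
N_\theta=\{n\in\cN:\nu_\infty(n)<\theta<\nu_0(n)\}.
\end{equation}
This is the kernel of the map from $\cN$ to $C_\theta=\cN_K/\{\nu_0>\theta\}\oplus\cN_K/\{\nu_\infty<\theta\}$. By \eqref{eq:val},
\[
C_\theta\simeq\bigoplus_{\beta\le\theta-h}W^-_\beta\oplus\bigoplus_{\beta\ge\theta+h}W^-_\beta\simeq\bigoplus_{\beta\le\theta+h}W^+_\beta\oplus\bigoplus_{\beta\ge\theta-h}W^+_\beta.
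\]
So $\cW^-\to C_\theta$ is surjective with kernel $\bigoplus_{J_\beta\ni\theta}W^-_\beta$, and $\cW^+\to C_\theta$ is injective with cokernel $\bigoplus_{\ol J_\beta\ni\theta}W^+_\beta$. We obtain exact sequences
\begin{equation}\label{eq:twoseq}
0\to\bigoplus_{J_\beta\ni\theta}W^-_\beta\to N_\theta\to L'\to0,\qquad
0\to N_\theta\to L\xrightarrow{(\alpha_\beta)}\bigoplus_{\ol J_\beta\ni\theta}W^+_\beta\to0.
\end{equation}
The $N_\theta$ form a subsheaf $N$ of the constant sheaf $\cN$, and \eqref{eq:twoseq} says that $L_{\le0}=N$ gives a coarse filtration.

If the triple came from a coarse filtration, we get that filtration back, because it is determined by the subspaces $W^-_\beta$ and the maps $\alpha_\beta$. In the other direction, the map $H^1_c(\R,N)\to H^1_c(\R,\cN)=\cN$ is the identity on $\cW^-$ and on $L'$, so it is bijective. It commutes with the maps to $L$, so it preserves $\cW^+$. It also preserves the grading of $\cW^+$, which is determined by $\nu_0$ and $\nu_\infty$.

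\emph{Step 2: from a Stokes filtration to a decorated triple.} By Lemma \ref{lem:split} there is a splitting on each $J_\beta$. Using it, let $W^-_\beta$ and $W^+_\beta$ be the sums of the $L_q$ for which $J_\beta$ is decreasing and increasing, respectively. Let $\alpha_\beta\colon L\to W_\beta^+$ be the projection. It kills $L_{\le0,\theta}$ for $\theta\in J_\beta$, hence also for $\theta\in\ol J_\beta$. So we have maps of sheaves between the two sides of each equality in \eqref{eq:coarse}.

On each stalk, the first map sends every chosen $L_q$ to a complement of $L_{<q,\theta}$ in $L_{\le q,\theta}$, so it is bijective. For generic $\theta$, the second map is filtered and bijective on graded pieces. It is then injective on all stalks, and bijective by a count of dimensions. Thus we have a coarse filtration. Give $W^-_\beta$ the induced filtrations and $W^+_\beta$ the quotient filtrations. They are split over $J_\beta$, and \eqref{eq:recover} holds.

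It remains to find splittings where two arcs meet, say at $\theta=\beta+h$. The case $\theta=\beta-h$ is the same. Take a splitting of $L$ near $\theta$, and let $E$ be the sum of the $L_q$ for which $J_\beta$ is decreasing. The projection $E\subset L_{<0,\theta-0}\to W^-_\beta$ is a filtered isomorphism to the left of $\theta$. The map $\alpha_{\beta+2h}\colon E\to W^+_{\beta+2h}$ is one to the right of $\theta$. By \eqref{eq:alpha} these two maps correspond under $d_0$. So the splitting of $E$ gives the required splitting.

\emph{Step 3: from a decorated triple to a Stokes filtration.} Define filtrations by \eqref{eq:recover}, and fix any $\theta$. Choose a complement $L_0$ of $L_{<0,\theta}$ in $L_{\le0,\theta}$. For $J_\beta\ni\theta$, lift $W^+_\beta$ to $L$ through the second sequence of \eqref{eq:twoseq}. By \eqref{eq:alpha}, the subspaces $W^-_{\theta\mp h}$ are lifts of the two remaining summands $W^+_{\theta\pm h}$. Hence
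\[
L=\bigoplus_{\ol J_\beta\ni\theta}W^-_\beta\ \oplus\ L_0\ \oplus\bigoplus_{J_\beta\ni\theta}W^+_\beta.
\]
Refine each summand by a splitting of the decoration near the point over $\theta$. The result splits \eqref{eq:recover} on both sides of $\theta$. This Stokes filtration induces the given decoration, which ends the proof.
\end{proof}

\subsection{Vanishing cycles}\label{subsec:quiver}

A \emph{quiver datum} consists of two local systems $V$ and $L$, a graded module $\bigoplus\Phi_\beta$, and equivariant families of maps
\[
p_\theta\colon L\xrightarrow{\sim}V,\qquad \can_\beta\colon L\to\Phi_\beta,\qquad \var_\beta\colon\Phi_\beta\to V.
\]
Here $p_\theta$ is defined and locally constant where $\Phi_\theta=0$, and we require
\[
p_{\beta+0}-p_{\beta-0}=\var_\beta\can_\beta.
\]
This is the usual description of a perverse sheaf on $\C^*$ whose singular points have distinct arguments $\beta$. The spaces $V$ and $L$ are its local systems near $0$ and $\infty$, and $p_\theta$ is continuation along a ray.

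Let $\cN$ be generated by the $\Phi_\beta$ and by symbols $[y,\theta]$, linear in $y\in L$, subject to
\begin{equation}\label{eq:relation}
[y,\theta']-[y,\theta]=\sum_{\theta<\beta<\theta'}\can_\beta y\qquad(\theta<\theta').
\end{equation}
Define $\partial\colon\cN\to V$ by $\partial[y,\theta]=p_\theta y$ and $\partial|_{\Phi_\beta}=\var_\beta$. Put
\[
N_\theta=[L,\theta],\qquad E_\beta=\Phi_\beta\oplus N_{\beta\pm0},\qquad W^-_\beta=\Phi_\beta,\qquad W^+_\beta=E_\beta\cap\ker\partial.
\]

\begin{proposition}\label{prop:quiver}
This construction is an equivalence from quiver data to elementary triples of width $0$, with $V=\cN/\cW^+$ and $L=\cN/\cW^-$. The maps $d_0$ and $d_\infty$ are the projections along $N_{\beta+0}$ and $N_{\beta-0}$. The space $N_\theta$ is recovered by \eqref{eq:Ntheta}.
\end{proposition}

\begin{proof}
In $E_\beta$, each of $W^+_\beta$ and $W^-_\beta$ is a complement of each of $N_{\beta+0}$ and $N_{\beta-0}$. So for any open interval $J\ni\theta$ and either sign,
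\begin{equation}\label{eq:sector}
N_\theta+\sum_{\beta\in J}E_\beta=N_\theta\oplus\bigoplus_{\beta\in J}W^\pm_\beta.
\end{equation}
For $J=\R$ this gives the two quotients. It also shows that the quotient of $\cN$ by $N_\theta+\sum_{\beta>\theta}E_\beta$ is $\bigoplus_{\beta<\theta}W_\beta^\pm$ for either sign. Letting $\theta\to+\infty$, we obtain the first equality of \eqref{eq:val} as in the previous proof, and the second is symmetric. We also see that $\nu_\infty<\theta<\nu_0$ on $N_\theta$, which identifies $d_0$ and $d_\infty$.

Conversely, take an elementary triple of width $0$ and an angle $\theta$ with $W^\pm_\theta=0$. Now both maps $\cW^\pm\to C_\theta$ are bijective, so the space \eqref{eq:Ntheta} maps isomorphically onto $L$ and onto $V$. This defines $[y,\theta]$ and $p_\theta$. The element $[y,\beta+0]-[y,\beta-0]$ lies in $\cW^-$ and satisfies $\nu_\infty\le\beta\le\nu_0$. So it lies in $W^-_\beta$, and we call it $\can_\beta y$. Let $\var_\beta$ be the projection $W^-_\beta\to V$. This is a quiver datum. The module it generates maps isomorphically to $\cN$, since both are extensions of $L$ by $\cW^-$. The two constructions are therefore inverse.
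\end{proof}

\subsection{Several slopes}

\begin{definition}
A \emph{filtered pair} is an inclusion $\cH^+\subset\cH^-$ of finitely generated $R$-modules with two finite filtrations indexed by $\lambda\in\Q_{\ge0}$. The filtration $\cH^+_{\ge\lambda}$ decreases from $\cH^+$ to $0$. The filtration $\cH^-_{\le\lambda}$ increases from $0$ to a submodule $\cH^-_{<\infty}$ of $\cH^-$. Their graded pieces are given gradings $\cW^\pm_\lambda=\bigoplus_\beta W^\pm_{\lambda,\beta}$. For every $\lambda$ we require that $\cH^-_{<\lambda}\cap\cH^+_{\ge\lambda}=0$, and that
\[
\cN_\lambda=\cH^-/(\cH^-_{<\lambda}+\cH^+_{>\lambda}),
\]
with its submodules $\cW^\pm_\lambda$, is elementary of width $\lambda$. A decoration of the pair is a decoration of all these triples.
\end{definition}

\begin{lemma}\label{lem:chain}
Filtered pairs with jumps among $\lambda_1<\dots<\lambda_n$ are equivalent to sequences of elementary triples of widths $\lambda_1,\dots,\lambda_n$, together with identifications
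\[
L_j:=\cN_{\lambda_j}/\cW^-_{\lambda_j}=\cN_{\lambda_{j+1}}/\cW^+_{\lambda_{j+1}}\qquad(1\le j<n).
\]
The pair is recovered by
\[
\cH^-=\cN_{\lambda_1}\times_{L_1}\dots\times_{L_{n-1}}\cN_{\lambda_n},\qquad \cH^+=\ker\big(\cH^-\to\cN_{\lambda_1}/\cW^+_{\lambda_1}\big).
\]
\end{lemma}

\begin{proof}
Given a pair, write $F_j=\cH^-_{\le\lambda_j}$ and $G_j=\cH^+_{>\lambda_j}$, with $F_0=0$. Both descriptions of $L_j$ give $\cH^-/(F_j+G_j)$. Since $(F_{j-1}+G_j)\cap F_j=F_{j-1}$, we have $\cH^-/F_{j-1}=\cN_{\lambda_j}\times_{L_j}\cH^-/F_j$. The formula follows by induction.

Given a sequence, the kernel of the map from the fibre product to $L_j$ is a direct sum $F_j\oplus G_j$. Here $F_j$ consists of the elements whose components after the $j$-th vanish, and $G_j$ of those whose first $j$ components vanish. These submodules define a filtered pair with the given triples.
\end{proof}

\begin{theorem}\label{thm:circle}
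Let $I$ be an index set of nonzero factors. The rule
\[
\cH^+=\Gamma_c(\R,L/L_{\le0})\ \subset\ \cH^-=H^1_c(\R,L_{\le0})
\]
gives an equivalence from Stokes filtered local systems indexed by $I\cup\{0\}$ to filtered pairs decorated by $I$. We have $L=\cH^-/\cH^+$ and $\gr_0L=\cH^-/\cH^-_{<\infty}$. In terms of local splittings:
\begin{itemize}
\item $\cH^-_{\le\lambda}$ is spanned by the classes $[v,\theta]$ with $\theta$ generic and $v\in L_q$, where $q<_\theta0$ has width $\le\lambda$;
\item $\cH^+_{\ge\lambda}$ consists of the sections which lie locally in the span of the $L_q$ with $q$ of width $\ge\lambda$.
\end{itemize}
\end{theorem}

\begin{proof}
We use induction on the number of slopes. If $I$ is empty, then $\cH^+=0$ and $\cH^-=L$. Otherwise let $I_1\subset I$ be the set of factors of largest slope, and $I'$ the rest. For $q\in I_1$ and $q'\in I'$, the order between $q$ and $q'$ is the order between $q$ and $0$. A Stokes filtration indexed by $I\cup\{0\}$ is therefore the same as a Stokes filtration $L^1_{\le q}$ indexed by $I_1\cup\{0\}$, together with a Stokes filtration of $L'=L^1_{\le0}/L^1_{<0}$ indexed by $I'\cup\{0\}$. For $q'\in I'\cup\{0\}$, the sheaf $L_{\le q'}$ is the preimage of $L'_{\le q'}$ in $L^1_{\le0}$.

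Apply Proposition \ref{prop:oneslope} to the first filtration and the induction hypothesis to the second. Lemma \ref{lem:chain} then gives an equivalence. The exact sequences
\[
0\to L^1_{<0}\to L_{\le0}\to L'_{\le0}\to0,\qquad 0\to L'/L'_{\le0}\to L/L_{\le0}\to L/L^1_{\le0}\to0
\]
identify $H^1_c(L_{\le0})$ with $H^1_c(L^1_{\le0})\times_{L'}H^1_c(L'_{\le0})$, and they give the stated filtrations. The classes $[v,\theta]$ span because every element of $W^-_{\lambda,\beta}$ is the image of such a class, for any $\theta\in J_{\lambda,\beta}$.
\end{proof}

\section{The Gale transform}\label{sec:gale}

We now single out a class of filtered pairs on which \eqref{eq:gale} defines a duality.

\subsection{Stokes data and Gale data}

A \emph{type} $\Theta$ consists of:
\begin{itemize}
\item a finite set of points $c\in\C^*$ with distinct arguments, and for each of them an index set $I_c$ of factors $cw+o(w)$;
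\item an index set $I_\infty$ of factors in $z$ of slopes $\ge1$, in which distinct leading coefficients of factors of slope $1$ have distinct arguments.
\end{itemize}

\begin{definition}\label{def:gale}
A \emph{Gale datum} of type $\Theta$ is a filtered pair, decorated by $I_\infty$ and the $I_c$, such that
\[
\cH^-=\cH^-_{\le1}\qquad\text{and}\qquad(1-T)\cH^-\subset\cH^+.
\]
We write $D$ for the inclusion $\cH^+\to\cH^-$. A \emph{Stokes datum} of type $\Theta$ is a quiver datum with $T=1$ on $V$, together with a decoration of its triple by the $I_c$ and a Stokes filtration on $L$ indexed by $I_\infty$.
\end{definition}

\begin{corollary}\label{cor:stokes-gale}
Stokes data and Gale data of type $\Theta$ form equivalent categories. If $\cN_0$ is the module attached to the quiver datum, then
\[
\cH^-=\cN_0\times_LH^1_c(\R,L_{<0}),\qquad \cH^+=\ker(\partial\colon\cH^-\to V),\qquad \cH^+_{>0}=\Gamma_c(\R,L/L_{<0}).
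\]
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop:quiver}, Lemma \ref{lem:chain} and Theorem \ref{thm:circle}. The two conditions in Definition \ref{def:gale} say that $\gr_0L=0$ and that $T=1$ on $V$.
\end{proof}

\subsection{The transform}

Consider the substitution $(z,w)\mapsto(w,-z)$. It sends $A^-_{\lambda,\beta}$ to $A^+_{1-\lambda,-\beta}$ and $A^+_{\lambda,\beta}$ to $A^-_{1-\lambda,\pi-\beta}$, preserving the parameter $t$. It also acts on factors, compatibly with their bands:
\begin{itemize}
\item a factor of slope $>1$ at infinity is replaced by its Legendre transform;
\item a member of $I_c$ becomes a factor at $w=\infty$;
\item a factor $-cz+o(z)$ at infinity becomes a factor attached to the point $w=c$, in the new dual variable $-z$.
\end{itemize}
This defines a type $\wh\Theta$. By Lemma \ref{lem:order}, the orders along each band are preserved.

\begin{lemma}
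Formulas \eqref{eq:gale}, with $\wh\cH^+_{\ge1-\lambda}=\cH^-_{\le\lambda}$, with $\wh\cH^-_{\le1-\lambda}=\cH^+_{\ge\lambda}$ and with the same decorations, define an equivalence $\Gale$ from Gale data of type $\Theta$ to Gale data of type $\wh\Theta$.
\end{lemma}

\begin{proof}
The modules $\cH^\pm$ are free, since their graded pieces are. The map $\wh D$ is defined over $R$, and its cokernel is killed by $1-T$. The conditions on intersections and codimensions in a filtered pair say that the two filtrations are opposite over $K$, and this is a symmetric condition.

If $\Delta$ is the map of the triple of width $\lambda$, the new triple of width $1-\lambda$ has $\wh\Delta=(1-T)\Delta^{-1}$. Its leading terms at $\wh T=\infty$ and at $\wh T=0$ are
\[
d_0^{-1}\colon W^-_{\lambda,\beta}\to W^+_{\lambda,\beta+\lambda\pi},\qquad -Td_\infty^{-1}\colon W^-_{\lambda,\beta}\to W^+_{\lambda,\beta+(2-\lambda)\pi}.
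\]
In the new gradings they have degrees $(1-\lambda)\pi$ and $-(1-\lambda)\pi$, as required. The gluing maps of the $W_B$ change only by signs, so the decorations carry over. Applying $\Gale$ twice replaces $D$ by $-T^{-1}D$ and shifts the angles of $\cH^\pm$ by $\mp\pi$. This is an equivalence, and hence so is $\Gale$.
\end{proof}

\section{Fourier $=$ Gale}\label{sec:fourier}

In this section we attach a Gale datum to an admissible module and prove Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Stokes data of a holonomic module}\label{subsec:module}

A solution of $M$ in a space of functions is a $\cD$-linear map $m\mapsto y_m$ to that space. Growth conditions on $y$ are meant for every $m$. Let $\ol\C$ be the plane completed by its circle of directions. On it we have the sheaves $\cA^{<0}\subset\cA\subset\ol\cO$ of holomorphic functions which, along the boundary, decay rapidly, grow moderately, or are unrestricted. We use the same notation on the circle of directions at a point of $\C$. We rely on the following classical results.

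\begin{enumerate}
\item[(F1)] \emph{Asymptotic existence} \cite[Ch.~IV and App.~1]{Mal91}. Near a singular point, the solutions $y\preceq e^q$ form a Stokes filtration $L_{\le q}$ of the local system $L$ of solutions. On the circle of directions, $\RHom(M,e^q\cA)=L_{\le q}$ and $\RHom(M,\cA^{<0})=L_{<0}$. In particular $\Hom(M,\ol\cO/\cA)=L/L_{\le0}$.
\item[(F2)] \emph{Stationary phase} \cite{Mal91,Sab08}. The factors of $\wh M$ at infinity are of three kinds. First, the $\wh q$, for the factors $q$ of $M$ of slope $>1$ at infinity. Second, the $cw+\wh q$, for the nonzero factors $q$ of $M$ at its singular points $c$. These two kinds have the same multiplicities as the $q$. Third, possibly $cw$, for $c$ singular. Every singular point contributes at least one factor.
\item[(F3)] \emph{Riemann--Hilbert} \cite[Ch.~I, II and IV]{Mal91}. A holonomic module is equivalent to a local system outside its singular points, together with extensions to a germ of analytic holonomic module at each singular point and to a germ of meromorphic connection at infinity. Germs of meromorphic connections are equivalent to Stokes filtered local systems. Regular holonomic germs are equivalent to their quivers of nearby and vanishing cycles.
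\item[(F4)] \emph{Moments.} We have $H^0(\ol\C,\cA^{<0})=0$, and the moments $\int\omega\wedge z^ndz$ $(n\ge0)$ of Dolbeault representatives $\omega$ identify $H^1(\ol\C,\cA^{<0})$ with the space of all sequences. Through the Cauchy transform, this is Malgrange's isomorphism $H^1(S^1,\cA^{<0})=\C[[1/z]]/\C\{1/z\}$ (see \cite{Mal91}), combined with $H^1_c(\C,\cO)=z^{-1}\C\{1/z\}$.
\end{enumerate}

From now on $M$ is admissible, of generic rank $a$, and hats refer to $\wh M$. The double transform is the pullback of $M$ by $z\mapsto-z$, so $\wh M$ is admissible too. By (F2), all factors of both modules at infinity have slope $\ge1$. Let $V$ be the space of solutions at $0$, and $L$ the Stokes filtered local system of solutions at infinity.

Let $c$ be a singular point. Given a direction of $w$, slit a small disc around $c$ along the half-line $(z-c)w\le0$. The \emph{vanishing cycles} are the germs of solutions $\varphi$ of $M$ in holomorphic functions on the slit disc, modulo those holomorphic on the disc. In other words, they are hyperfunction solutions carried by the slit. They can be continued around $c$, and so form a local system $\Phi_c$ on the band $\arg z=\arg c$.

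The \emph{local Laplace transform} of $\varphi$ is $\wh\varphi(w)=\int\varphi\,e^{zw}dz$, taken along a small loop around $c$ which starts and ends on the slit. Modulo $e^{cw}O(e^{-\epsilon|w|})$ it is well defined and solves $\wh M$. It is $e^{cw}O(e^{\delta|w|})$ for every $\delta>0$. By (F1) we obtain a morphism of local systems
\begin{equation}\label{eq:localLaplace}
\Phi_c\longrightarrow\gr_c\wh L,
\end{equation}
where $\gr_c\wh L$ is the subquotient of $\wh L$ made up of the factors $cw+o(w)$. We filter $\Phi_c$ by the conditions $\wh\varphi\preceq e^q$. This filtration depends only on the germ of $M$ at $c$. It is a Stokes filtration because \eqref{eq:localLaplace} is bijective. This classical fact will be reproved in Step 5 of the proof of Theorem \ref{thm:main}, and is not used before.

For $\beta\equiv\arg c$, let $\Phi_\beta$ be the fibre of $\Phi_c$ whose slit points towards $0$. Its elements extend to hyperfunction solutions along the segment $[0,c]$. The \emph{jump} across a ray is the value on the side of larger arguments minus the value on the other side. Let $\var_\beta\varphi\in V$ be the jump of $\varphi$. For $y\in L$, let $\can_\beta y$ be the hyperfunction obtained by continuing $y$ to both sides of the segment. With the continuations $p_\theta$, this is a quiver datum. Together with the Stokes filtration of $L$, it gives a filtered pair $\cH^+\subset\cH^-$ as in Corollary \ref{cor:stokes-gale}.

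We need a cohomological description of this pair. Put
\[
S=\RHom(M,\cA)=\RHom(M,\cA^{<0}),\qquad \ol S=\RHom(M,\ol\cO).
\]
On $\C$ both are the solution complex of $M$. On the boundary they are $L_{<0}$ and $L$. We pull them back by polar coordinates to $Y=[0,\infty]\times\R$ and $Y'=(0,\infty]\times\R$. If the ray of argument $\theta$ contains no singular point, the hyperfunction on it with jump $v\in L$ defines a class $[v,\theta]\in H^1_c(Y,\ol S)$. If $v\in L_{<0,\theta}$, it defines a class in $H^1_c(Y,S)$. So does each $\varphi\in\Phi_\beta$. We call these two kinds of classes in $H^1_c(Y,S)$ \emph{radial chains}.

\begin{lemma}\label{lem:chains}
We have $\cN_0=H^1_c(Y,\ol S)$, $\cH^-=H^1_c(Y,S)$ and $\cH^+=H^1_c(Y',S)$, and the cohomology vanishes in all other degrees. The module $\cH^-$ is spanned by radial chains. The local system $W_B$ on the band $\arg z=\arg c$ of width $0$ is $\Phi_c$. If a class in $\cH^+$ is supported in a closed sector, its image in $\cW^+_0$ involves only angles of that sector.
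\end{lemma}

\begin{proof}
Remove from $[0,\infty)\times\R$ thin open neighbourhoods of the lifts of the segments $[0,c]$. What remains is homeomorphic to a closed half-plane, on which $S$ is constant and so has no compactly supported cohomology. Hence $R\Gamma_c([0,\infty)\times\R,S)$ is $\bigoplus\Phi_\beta$ in degree $1$. It follows that $H^1_c(Y,\ol S)$ and $H^1_c(Y,S)$ are extensions of $L$ and of $H^1_c(\R,L_{<0})$ by $\bigoplus\Phi_\beta$.

The function equal to $y\in L$ on the slit sector between two rays, and to zero elsewhere, gives the relation \eqref{eq:relation}. So $\cN_0=H^1_c(Y,\ol S)$, and $H^1_c(Y,S)$ is the fibre product in Corollary \ref{cor:stokes-gale}. It is spanned by radial chains by Theorem \ref{thm:circle}. Restriction to $\{0\}\times\R$ is the surjection $\partial$, which gives the claim for $Y'$.

The same computation in an open sector shows that the classes of $\cN_0$ supported there form the space \eqref{eq:sector}. This proves the last claim. It also shows that a hyperfunction solution carried by the radial half-line from $c$ to infinity has its class in $W^+_\beta$. Turning the slit to the segment $[0,c]$ through the side of larger arguments changes this class by an element of $N_{\beta+0}$. Through the other side, the change lies in $N_{\beta-0}$. By Proposition \ref{prop:quiver}, the two parallel transports in $\Phi_c$ are $d_0$ and $d_\infty$.
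\end{proof}

The filtrations on the $\Phi_c$ thus decorate the triple of width $0$. This defines the Stokes datum of $M$, and $G(M)$ is the corresponding Gale datum. We say that $M$ is of type $\Theta$ if $G(M)$ is.

\subsection{The Mellin transform}

Let $f\in\cH^-$ and $m\in M$. Evaluation at $m$ gives a class in $H^1_c(Y,\cA^{<0})$. We represent it by a $(0,1)$-form and integrate against $z^{s-1}dz$. The result $\cM f_m(s)$ is holomorphic for $\Re s>0$. By Stokes' formula, with a suitable choice of sign,
\[
\cM[v,\theta]_m(s)=\int_0^{e^{i\theta}\infty}v_m(z)z^{s-1}dz.
\]
For $\varphi\in\Phi_\beta$ one integrates the jump along the segment and $\varphi_m$ along a small loop around $c$. We have $\cM(Tf)=e^{2\pi is}\cM f$. If $f\in\cH^+$, then $\cM f$ is entire. In that case, for $\Re s\ll0$, it may also be computed from a representative in $H^1_c(Y',\cA)$.

\begin{lemma}\label{lem:mellin}
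The modules $\cH^\pm$ have rank $a+\wh a$, and $\cM$ is injective on $\cH^-$.
\end{lemma}

\begin{proof}
Send a sequence of moments $(\mu_n)$ to $\sum\mu_nw^n/n!$. By (F4), this identifies $H^1(\ol\C,\cA^{<0})$ with $\C[[w]]$, where $z$ acts as $\partial_w$ and $\partial_z$ as $-w$. Since $\wh M$ is nonsingular at $0$, we get
\[
H^0(\ol\C,S)=0,\qquad H^1(\ol\C,S)=\Hom(\wh M,\C[[w]])=\wh V.
\]
The space $Y'$ is the universal cover of $\ol\C\smallsetminus\{0\}$, so Lemma \ref{lem:chains} gives $\cH^+/(1-T)\cH^+=H^1_c(\ol\C\smallsetminus\{0\},S)$. This is an extension of $\wh V$ by $V$, which proves the first claim.

The resulting surjection $\cH^+\to\wh V$ is $f\mapsto\sum\cM f(n+1)w^n/n!$. It kills $(1-T)\cH^-$, which has codimension $\wh a$ in $\cH^+$ and is therefore its kernel. Now suppose $\cM f=0$. Since $s\,\cM f_m(s)\to(\partial f)_m(0)$ as $s\to0$, we have $\partial f=0$. So $f$ lies in $\cH^+$ and maps to zero in $\wh V$. Hence $f=(1-T)g$, and $\cM g=0$. Repeating the argument gives $f\in\bigcap_n(1-T)^n\cH^-=0$.
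\end{proof}

\subsection{Stokes data of the Fourier transform}

\begin{theorem}\label{thm:main}
For every admissible holonomic module $M$ there is a natural isomorphism $G(\wh M)\simeq\Gale(G(M))$.
\end{theorem}

\begin{proof}
In this proof $\wh\cH^\pm$ and $\wh W^\pm$ denote the objects attached to $\wh M$.

\emph{Step 1: the Laplace transform of a chain.} Let $f$ be a radial chain of argument $\theta$, and let $F_m(w)$ be the integral of $e^{zw}dz$ against it. For small $\epsilon>0$, let $Z\subset\ol\C$ be the closure of the half-plane $\Re(e^{i\theta}w)\ge\epsilon$, and let $U$ be its complement. Elements of $L_{<0,\theta}$ decay at least exponentially, so $F_m\in\Gamma(U,\cA)$. Integration by parts produces boundary terms only at $z=0$, so $F$ is a solution of $\wh M$ modulo polynomials. Since $\Gamma(\ol\C,\cA)=\C[w]$ and $H^0_Z(\cA)=0$, it defines an element of
\[
\Hom\big(\wh M,H^1_Z(\cA)\big)=H^1_Z(\wh S).
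\]
Lift $Z$ to the sector $|\arg w+\theta|\le\pi/2$ of $Y'$. We obtain a class in $\wh\cH^+$.

For $\Re s\ll0$, the Mellin transform of this class is $\pm\int_\gamma F_m(w)w^{s-1}dw$, with a universal sign. Here $\gamma\subset U$ separates $0$ from $Z$ and goes to infinity with arguments $-\theta\pm3\pi/4$. The double integral converges absolutely, and Hankel's formula gives
\[
\int_\gamma e^{zw}w^{s-1}dw=\frac{2\pi i\,z^{-s}}{\Gamma(1-s)}.
\]
After dividing by $\pm2\pi i$, we have a class $\cL f\in\wh\cH^+$ with
\begin{equation}\label{eq:gamma}
\cM(\cL f)(s)=\frac{\cM f(1-s)}{\Gamma(1-s)}.
\end{equation}
By Lemmas \ref{lem:chains} and \ref{lem:mellin}, this formula defines an injective linear map $\cL\colon\cH^-\to\wh\cH^+$. It is natural in $M$ and satisfies $\cL T=\wh T^{-1}\cL$.

\emph{Step 2: the factorisation.} Apply Step 1 to $\wh M$. Identify chains of the double transform with chains of $M$ by the rotation through $+\pi$, which multiplies Mellin transforms by $e^{i\pi s}$. After multiplying by $-2\pi i$, we obtain an injective map $\cL'\colon\wh\cH^-\to\cH^+$. By \eqref{eq:gamma}, the composite $\cL'\cL$ multiplies Mellin transforms by
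\[
\frac{-2\pi i\,e^{i\pi s}}{\Gamma(s)\Gamma(1-s)}=1-e^{2\pi is}.
\]
Hence $\cL'\cL=1-T$. Consider the inclusions
\[
(1-T)\cH^-=\cL'\cL\cH^-\subset\cL'\wh\cH^+\subset\cL'\wh\cH^-\subset\cH^+\subset\cH^-.
\]
The total codimension is $a+\wh a$, by Lemma \ref{lem:mellin}. The second and fourth inclusions have codimensions $\wh a$ and $a$. So the other two are equalities, and $\cL$ and $\cL'$ are bijective. They identify the inclusion $\wh\cH^+\subset\wh\cH^-$ with $(1-T)D^{-1}$.

We show that they respect the remaining structure. Everything we prove about $\cL$ also applies to $\cL'$, with the angles of the target shifted by $\pi$.

\emph{Step 3: widths.} Let $\lambda<1$. The module $\cH^-_{\le\lambda}$ is spanned by segments and by chains $[v,\theta]$ with $v=O(\exp(-\delta|z|^{1/\lambda}))$. For such a chain, $F$ is entire and
\[
F=O\big(\exp(C|w|^{1/(1-\lambda)})\big).
\]
Its germs at infinity form a section of $\Hom(\wh M,\ol\cO/\cA)=\wh L/\wh L_{<0}$ supported in $Z$. By construction, $\cL f$ is a fixed multiple of this section, seen in $\wh\cH^+_{>0}$. By Theorem \ref{thm:circle},
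\begin{equation}\label{eq:filtered}
\cL\,\cH^-_{\le\lambda}\subset\wh\cH^+_{\ge1-\lambda}.
\end{equation}
For $\lambda=1$ this is an equality by Step 2.

Let $r_\lambda$ be the rank of $\cW^\pm_\lambda$. For $\lambda>0$, the total multiplicity of the factors of width $\lambda$ is $\lambda r_\lambda$. So $\sum\lambda r_\lambda=a$, and likewise $\sum\lambda\wh r_\lambda=\wh a$. Integrate the ranks of the two sides of \eqref{eq:filtered} over $\lambda\in[0,1]$. The left side gives $\sum(1-\lambda)r_\lambda=\wh a$, and the right side gives $\sum\lambda\wh r_\lambda=\wh a$. The ranks are right-continuous step functions of $\lambda$, so they agree everywhere. Both sides are direct summands of $\wh\cH^+$, so \eqref{eq:filtered} is an equality.

\emph{Step 4: angles.} Let $x\in W^-_{\lambda,\beta}$. If $\lambda>0$, then $x$ is represented by a chain $[v,\theta]$ for every generic $\theta\in J_{\lambda,\beta}$. If $\lambda=0$, it is represented by a segment of argument $\theta=\beta$. The transform of this chain is supported in $|\arg w+\theta|\le\pi/2$. So the image of $x$ can have a component in $\wh W^+_{1-\lambda,\gamma}$ only if the closed interval of length $(1-\lambda)\pi$ centred at $\gamma$ lies in this range. For $\lambda<1$ this follows from \eqref{eq:coarse}, and for $\lambda=1$ from Lemma \ref{lem:chains}.

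Thus $|\gamma+\theta|\le\lambda\pi/2$ for all the allowed $\theta$, which forces $\gamma=-\beta$. With Step 3, we see that $\cL$ induces bijections $W^-_{\lambda,\beta}\to\wh W^+_{1-\lambda,-\beta}$. Similarly $\cL'$ induces bijections $\wh W^-_{1-\lambda,\pi-\beta}\to W^+_{\lambda,\beta}$. This proves the theorem apart from the decorations. In particular the local systems on corresponding bands are identified, up to signs in the gluing maps.

\emph{Step 5: decorations.} First let $0<\lambda<1$. Take a generic point $(\theta,\wh\theta)$ of $A^-_{\lambda,\beta}$ and a factor $q$ on this arc. An element of $W^-_{\lambda,\beta,\le q}$ is represented by a chain $[v,\theta]$ with $v\preceq e^q$ at $\theta$. By Lemma \ref{lem:saddle}(a), $F\preceq e^{\wh q}$ at $\wh\theta$. So $\cL$ maps $W^-_{\lambda,\beta,\le q}$ into $\wh W^+_{1-\lambda,-\beta,\le\wh q}$. The two spaces have the same dimension, by (F2) and Lemma \ref{lem:order}. Hence the decorations agree on the arcs $A^-$. The same argument for $\cL'$ treats the arcs $A^+$.

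Next let $\lambda=0$, and consider the band of a singular point $c$. No other singular point has the same argument. So the factors of $\wh M$ on the corresponding band of width $1$ are exactly those of the form $cw+o(w)$. By Step 2 of the proof of Proposition \ref{prop:oneslope}, its Stokes filtered local system is $\gr_c\wh L$, up to signs in the gluing maps.

On the arc $\Re(cw)>0$, the integral over the whole segment $[0,c]$ differs from the local Laplace transform by $e^{cw}O(e^{-\epsilon|w|})$. So on this arc the identification of Step 4 is a nonzero multiple of \eqref{eq:localLaplace}. Both maps commute with the gluing up to sign, so the same holds on the other arc. Hence \eqref{eq:localLaplace} is bijective, and the decorations agree by the definition of the filtration on $\Phi_c$. The case $\lambda=1$ follows by exchanging the roles of $M$ and $\wh M$.
\end{proof}

\subsection{The classification}

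\begin{theorem}\label{thm:classification}
The functor $G$ is an anti-equivalence from admissible holonomic modules of type $\Theta$ to Gale data of type $\Theta$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:stokes-gale} we may work with Stokes data. By (F2), a module is regular at $c$ exactly when the filtration of $\Phi_c$ involves only the factor $cw$. So by (F3) the theorem holds for the types in which $I_c=\{cw\}$ for all $c$.

Fix $c\neq0$. Consider the modules with no singular point other than $c$ and no factor at infinity other than $-z$. By (F2), their Fourier transforms are the modules with at most a regular singularity at $1$ and with factors $cw+o(w)$ at infinity. The theorem holds for the latter class. The Fourier transform and $\Gale$ are equivalences, so by Theorem \ref{thm:main} it holds for the former class too.

By (F3), the former class is equivalent to the category of holonomic germs at $c$. Its Stokes data amount to a quiver of nearby and vanishing cycles at $c$, with a Stokes filtration on $\Phi_c$. So germs at $c$ are anti-equivalent to these local data. Using (F3) once more to glue the germs, we obtain the theorem for every type.
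\end{proof}

\subsection{Configurations of subspaces}

Setting $T=1$ gives Gale duality in its usual form.

\begin{corollary}\label{cor:config}
For every admissible $M$ there is a natural exact sequence
\[
0\longrightarrow V\xrightarrow{\,1-T\,}\cH^+/(1-T)\cH^+\longrightarrow\wh V\longrightarrow0.
\]
Suppose that $M$ is a connection on $\mathbb A^1$ all of whose factors at infinity have the same width $\lambda<1$. Then the sequence reads
\[
0\longrightarrow V\xrightarrow{(\alpha_\beta)}\bigoplus_{\beta\bmod2\pi}W^+_{\lambda,\beta}\longrightarrow\wh V\longrightarrow0,
\]
and the images of the summands are the recessive subspaces of $\wh V$.
\end{corollary}

\begin{proof}
We have $V=\cH^-/\cH^+$. By Theorem \ref{thm:main}, $\wh V=\cH^+/(1-T)\cH^-$ and $W^+_{\lambda,\beta}=\wh W^-_{1-\lambda,\pi-\beta}$. It remains to compute the first map. Represent $y\in V$ by $(y,\sigma)$ as in \eqref{eq:model}. The components of $(1-T)\sigma$ in the degrees $\beta+2\pi\Z$ form a telescoping sum, whose value is $\alpha_\beta(y)$.
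\end{proof}

For a symmetric irregular class, $W^-_{\lambda,\beta}$ is the recessive line and $\ker\alpha_\beta$ is the subdominant hyperplane in the direction $\beta$, by \eqref{eq:recover}. The second sequence is then the one which defines the categorical Gale transform in \cite{DH26}. Applying the corollary to $M$ and to $\wh M$ gives the two assertions of \cite[Theorem 1.1]{DH26}, up to the sign convention for $w$.

\section{Stokes filtrations at finite distance}\label{sec:local}

In this section we compare the filtration on the vanishing cycles at a singular point $c$ with the Stokes filtration on the solutions.

Put $u=z-c$, and let $\widetilde\cO$ be the space of germs of holomorphic functions on the Riemann surface of $\log u$. The nearby and vanishing cycles are the $R$-modules
\[
\Psi=\Hom(M,\widetilde\cO),\qquad \Phi=\Hom(M,\widetilde\cO/\cO).
\]
The map $\can\colon\Psi\to\Phi$ is the projection, and $\var\colon\Phi\to\Psi$ is induced by $1-T$. Up to a sign and a choice of branches, these are the maps of \S\ref{subsec:module}.

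We use the angles $\theta=\arg u$ for $\Psi$ and $\vartheta=-\arg w$ for $\Phi$. Section \ref{sec:pairs} applies equally with this orientation. The germ of $\varphi\in\Phi$ at $\vartheta$ is its branch on $|\arg u-\vartheta|<\pi$. We drop the factor $e^{cw}$ from $\wh\varphi$, so that $\Phi$ is filtered by factors of slope $<1$. Let $\cP^+\subset\cP^-$ and $\cQ^+\subset\cQ^-$ be the decorated pairs which Theorem \ref{thm:circle} attaches to $\Psi$ and $\Phi$.

\begin{theorem}\label{thm:local}
The maps $\can$ and $\var$ lift to natural $R$-linear maps
\[
\Can\colon\cP^-\to\cQ^-,\qquad \Var\colon\cQ^-\to\cP^-,\qquad \Var\Can=1-T,\qquad \Can\Var=1-T.
\]
They restrict to isomorphisms $\Can\colon\cP^+_{\ge\lambda}\to\cQ^+_{\ge\lambda+1}$ and $\Var\colon\cQ^-_{\le\lambda+1}\to\cP^-_{\le\lambda}$. These identify
\[
W^+_{\lambda,\beta}(\Psi)=W^+_{\lambda+1,\beta}(\Phi),\qquad W^-_{\lambda,\beta}(\Psi)=W^-_{\lambda+1,\beta-\pi}(\Phi),
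\]
together with their decorations, the factors being matched by the Legendre transform. Consequently
\[
\cP^-=\cQ^-\times_\Phi\Psi,\qquad \cQ^-=\cP^-\times_{\gr_0\Psi}\gr_0\Phi.
\]
\end{theorem}

The first formula computes the Stokes filtration of $\Psi$ from the Stokes datum of \S\ref{subsec:module}. The second computes $\Phi$, with its filtration, from the Stokes filtration of $\Psi$ and the maps $\gr_0\Psi\rightleftarrows\gr_0\Phi$ induced by $\Can$ and $\Var$.

\begin{proof}
The Legendre transform sends the point $\theta=\beta+\lambda t$ of an increasing interval to $\vartheta=\theta+t$. On a decreasing interval it sends it to $\vartheta=\theta+t-\pi$. By (F2) and Lemma \ref{lem:order}, the spaces $W^\pm$ which we want to identify have the same dimensions, and so do the steps of their decorations. It is therefore enough to construct injections which respect the decorations. We write $J_\vartheta$ for $J_{1,\vartheta}$.

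\emph{Step 1: dominant quotients.} By Cauchy's formula, for $\arg u\in J_\vartheta$ we have
\[
\varphi(u)\equiv\pm\frac1{2\pi i}\int^{e^{-i\vartheta}\infty}\wh\varphi(w)e^{-uw}dw\pmod\cO.
\]
If $\wh\varphi$ is moderate at $\vartheta$, it follows that $\varphi$ is moderate on $J_\vartheta$. If $\wh\varphi=O(\exp(C|w|^{1/(1+\lambda)}))$ at $\vartheta$, then $\varphi=O(\exp(C'|u|^{-1/\lambda}))$ locally on $J_\vartheta$. Conversely, this last bound on a neighbourhood of $\ol J_\vartheta$ implies the bound on $\wh\varphi$. To see this, integrate along a circular arc of radius $|w|^{-\lambda/(1+\lambda)}$ and two rays just outside $\ol J_\vartheta$.

By (F1), each $\varphi\in\Phi$ defines a section $\varphi^\sharp$ of $\Hom(M,\ol\cO/\cA)=\Psi/\Psi_{\le0}$ over $\R$. We define an $R$-linear map
\[
\mu\colon\Gamma(\R,\Phi/\Phi_{\le0})\longrightarrow\Gamma(\R,\Psi/\Psi_{\le0})
\]
by requiring that $\mu\tau=\varphi^\sharp$ on $J_\vartheta$ whenever $\varphi$ represents the germ $\tau_\vartheta$. By the first estimate, this does not depend on $\varphi$. The germ it prescribes at $\theta$ is locally constant in $\vartheta\in J_\theta$, so it does not depend on $\vartheta$ either.

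By the second estimate, $\mu$ maps $\cQ^+_{\ge\lambda+1}$ into $\cP^+_{\ge\lambda}$. Moreover, if the graded part of $\tau\in\cQ^+_{\ge\lambda+1}$ vanishes at $\vartheta$, then that of $\mu\tau$ vanishes on $J_\vartheta$. Comparing supports, we see that $\mu$ maps $W^+_{\lambda+1,\beta}(\Phi)$ into $W^+_{\lambda,\beta}(\Psi)$.

This map is injective. Indeed, suppose that $\mu\tau\in\cP^+_{>\lambda}$ and that $\varphi$ represents $\tau$ near $\vartheta$. Then $\varphi^\sharp=\mu\tau$ on a neighbourhood of $\ol J_\vartheta$, and the converse estimate gives $\tau\in\cQ^+_{>\lambda+1}$. The map respects the decorations by Lemma \ref{lem:saddle}(c). So it is an isomorphism.

It follows that $\mu$ is bijective. It is also bijective on the sections with support bounded below, and on those with support bounded above. For all these spaces are filtered, with graded pieces that are products of the $W^+$.

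\emph{Step 2: the two maps.} We have $\mu(\ol{\can y})=\ol y$ and $(1-T)\mu(\ol\varphi)=\ol{\var\varphi}$. So in the model \eqref{eq:model} we can put
\[
\Can(y,\sigma)=(\can y,\mu^{-1}\sigma),\qquad \Var(\varphi,\tau)=(\var\varphi,(1-T)\mu\tau).
\]
Both composites are $1-T$, and $\Can$ restricts to $\mu^{-1}$ on $\cP^+$.

\emph{Step 3: recessive subspaces.} For $v\in\Psi_{<0,\theta}$, consider the Cauchy transform
\[
\varphi(u)=\frac1{2\pi i}\int_0^{\epsilon e^{i\theta}}\frac{v(x)}{u-x}dx,\qquad \theta-2\pi<\arg u<\theta.
\]
It defines an element of $\Phi$ with $\var\varphi=v$, and $\varphi^\sharp$ vanishes on $[\theta-2\pi,\theta]$. For $\vartheta\in J_{\theta-\pi}$ we have $\wh\varphi=\pm\int_0^{\epsilon e^{i\theta}}v\,e^{uw}du$, so $\varphi\in\Phi_{<0,\vartheta}$. Therefore
\[
\Var[\varphi,\theta-\pi]=\big(v,\ 1_{\ge\theta-\pi}\varphi^\sharp-1_{\ge\theta+\pi}T\varphi^\sharp\big)=\big(v,\ 1_{\ge\theta}(1-T)\varphi^\sharp\big)=[v,\theta].
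\]
The map $\Var$ is injective on the free module $\cQ^-_{<\infty}$, because $\Can\Var=1-T$. So the rule $[v,\theta]\mapsto[\varphi,\theta-\pi]$ defines an $R$-linear map $\kappa\colon\cP^-_{<\infty}\to\cQ^-_{<\infty}$ with $\Var\kappa=1$.

If $v=O(\exp(-\delta|u|^{-1/\lambda}))$, then $\wh\varphi=O(\exp(-\delta'|w|^{1/(1+\lambda)}))$ locally on $J_{\theta-\pi}$. So $\kappa$ maps $\cP^-_{\le\lambda}$ into $\cQ^-_{\le\lambda+1}$. These modules have equal ranks, so $\kappa$ is injective on the graded pieces.

An element of $W^-_{\lambda,\beta}(\Psi)$ has a representative $[v,\theta]$ for every $\theta\in J_{\lambda,\beta}$. Its image then has a representative $[\varphi,\vartheta]$ for every $\vartheta\in J_{\lambda+1,\beta-\pi}$. By \eqref{eq:coarse} the image lies in $W^-_{\lambda+1,\beta-\pi}(\Phi)$. Lemma \ref{lem:saddle}(b) shows that the decorations are respected. Hence $\kappa$ is an isomorphism, with inverse $\Var$.

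Finally, $\Can$ is bijective between the kernels of $\cP^-\to\Psi$ and $\cQ^-\to\Phi$. Likewise $\Var$ is bijective between the kernels of $\cQ^-\to\gr_0\Phi$ and $\cP^-\to\gr_0\Psi$. This gives the two fibre products.
\end{proof}

The Fourier transform of an irreducible connection is defined through its minimal extension. In that case the Stokes filtration of $\Psi$ is all that is needed.

\begin{corollary}\label{cor:minimal}
If $M$ has no nonzero submodule or quotient supported at $c$, then $\Var$ identifies the pair $\cQ^+\subset\cQ^-$ with
\[
(1-T)\cP^+\ \subset\ \cP^-_{<\infty}+(1-T)\cP^-.
\]
\end{corollary}

\begin{proof}
Let $\delta_c=\cO(*c)/\cO$. Suppose $\Var(\varphi,\tau)=0$. Then $\varphi$ is single-valued. The section $\mu\tau$ is periodic and vanishes near $-\infty$, so it is zero. Hence $\varphi^\sharp=0$, and $\varphi$ is a morphism $M\to\delta_c$. It must vanish, so $\Var$ is injective.

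Now take a linear form on $\cQ^-$ which kills $\cQ^-_{<\infty}+\Can\cP^-$. It is $T$-invariant and kills $\cQ^+$. By Theorem \ref{thm:circle} it is a morphism of Stokes filtered local systems $\Phi\to\C$ which kills $\can\Psi$. This is a morphism from the Stokes datum of $M$ to that of $\delta_c$. By Theorem \ref{thm:classification} it comes from a morphism $\delta_c\to M$, so it vanishes. Thus $\cQ^-=\cQ^-_{<\infty}+\Can\cP^-$, and applying $\Var$ gives the result.
\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{Two widths}

Let $M$ be the irreducible module with solution $y=(1+z)^\rho e^{-z}$, where $\rho\notin\Z$, and put $\eta=e^{2\pi i\rho}$. The widths are $0$ and $1$. A basis of $\cH^-$ is given by the segment $f_0$ of argument $\pi$ and the ray $f_1$ of argument $0$, both with jump $y$. By \eqref{eq:relation}, a basis of $\cH^+$ is given by $g_0=f_0-f_1$ and the generator $g_1=(\eta-1)f_0+(1-\eta T)f_1$ of $\cH^+_{\ge1}$. Thus
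\[
D=\begin{pmatrix}1&\eta-1\\-1&1-\eta T\end{pmatrix},\qquad
\wh D=(1-T)D^{-1}=\frac1\eta\begin{pmatrix}1-\eta T&1-\eta\\1&1\end{pmatrix}.
\]
The local system of $\wh M$ at infinity is $\cH^+/(Rg_1+R\wh Df_0)=R/(1-\eta T)$, on which $\wh T=\eta$. This agrees with the solution $(1-w)^{-\rho-1}e^{-w}$ of $\wh M$.

\subsection{A ramified singularity at finite distance}

Let $k$ and $r$ be coprime positive integers. Suppose that $M$ is a minimal extension at $c$, and that its solutions near $c$ are spanned by the $r$ branches of $u^\rho\exp(u^{-k/r})$. The decreasing intervals of $\Psi$ are spaced by $2\pi/k$. So $\cP^-=\C[X^{\pm1}]$, where $T=X^k$ and the monomials span the recessive lines. The Stokes filtration is split, and each factor returns to a decreasing interval after $r$ steps. After rescaling the monomials we get $\cP^+=(1-\eta X^r)\cP^-$ for some $\eta\in\C^*$. Corollary \ref{cor:minimal} gives
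\[
\Phi=\C[X^{\pm1}]\big/\big((1-X^k)(1-\eta X^r)\big).
\]
So $\gr_c\wh L$ has rank $k+r$, and its recessive vectors $v_n=X^n$ satisfy
\[
v_n-\eta v_{n+r}-v_{n+k}+\eta v_{n+k+r}=0.
\]
This recurrence determines its Stokes filtration by \eqref{eq:recover}. These Stokes data were computed by a different method in \cite{HS}. For $k=r=1$ we have $\eta=e^{2\pi i\rho}$, and the middle coefficient $1+\eta=2e^{\pi i\rho}\cos\pi\rho$ is, up to normalisation, the Stokes multiplier of Bessel's equation.

\end{document}
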